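# Symplectic Cohomology Supported on an Arc

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how small a compact subset $K$ of a closed symplectic manifold can be while the symplectic cohomology with support on $K$ still equals quantum cohomology. We prove that in every simply connected closed symplectic manifold of dimension at least four, $K$ can be an arc. More precisely, a homeomorphism carries any smooth arc to a set of volume zero whose complement has arbitrarily small stable displacement energy. Without simple connectivity, the same holds for any connected graph carrying the fundamental group. These sets are superheavy, and they are barriers for arbitrarily small balls. We also prove a smooth counterpart: $K$ can be the union of two arbitrarily small Darboux balls. It follows that the manifold is covered by three stably displaceable sets. Dimension one, two balls and three sets are all optimal.

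## 1. Introduction

### 1.1. A conceptual overview

Let $M$ be a closed symplectic manifold of dimension $2n$. Varolgunes [Va] attaches to each compact set $K\subset M$ a complex $SC^*_M(K)$ over the Novikov ring. For $K=M$ it computes quantum cohomology, so over the Novikov field $\Lambda$ there is a restriction map
$$QH^*(M;\Lambda)\longrightarrow SH^*_M(K;\Lambda). \tag{1.1}$$

The local-to-global approach to Floer theory rests on two facts about these complexes. They satisfy descent for Poisson commuting sets [Va]. Moreover, Groman [Gr] shows that if $K$ lies in a Liouville domain and has small boundary depth, then $SC^*_M(K)$ is a deformation of an intrinsic complex. The approach is most effective when (1.1) is an isomorphism for a single small set. The model examples are skeleta of suitable divisor complements [TV, BSV].

This picture suggests that a support needs substantial geometry of its own in order to carry Floer theory. To our knowledge, all sets in the literature with $SH^*_M(K;\Lambda)\neq0$ have topological dimension at least $n$. Groman asks how far the ambient theory is governed by the local geometry of the support. Swoboda and Ziltener [SZ] ask how much symplectic geometry a small set can carry. We consider the following form of these problems.

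**Question.** *How small and how simple can $K$ be if (1.1) is nonzero, or an isomorphism?*

We show that the topological threshold is dimension one, whatever the value of $n$. For $n\ge2$, all the quantum cohomology of $\mathbb{CP}^n$ is supported on a topologically standard arc. The same is true for a K3 surface and for a quintic threefold. The mechanism is already visible among smooth supports: two tiny balls, each invisible to Floer theory over $\Lambda$, can together see all of $M$.

### 1.2. Main results

In all that follows, $M$ is closed and connected, and $d=\dim M=2n\geq4$. The *stable displacement energy* $e_{\rm st}(X)$ of a compact set $X$ is the Hofer displacement energy of $X\times S^1$ in $M\times T^*S^1$. We call $K\subset M$ **$\epsilon$-full** if
$$e_{\rm st}(X)<\epsilon\qquad\text{for every compact }X\subset M\setminus K .$$
A compact $\epsilon$-full set is a stable stem in the sense of Entov and Polterovich [EP09].

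**Arcs and graphs.** A *graph in $M$* is a one-dimensional subcomplex of a smooth triangulation, without isolated vertices. A smooth compact arc is an example.

**Theorem A (summary).** *Let $\Gamma_0$ be a connected graph in $M$.*

1. *Fullness. Suppose $\pi_1(\Gamma_0)\to\pi_1(M)$ is onto. For every $\epsilon>0$ there is a homeomorphism $f$ of $M$, isotopic to the identity, such that $f(\Gamma_0)$ has volume zero and is $\epsilon$-full.*
2. *Localization. Suppose $\Gamma_0$ lies in a connected open neighborhood $U$ of a heavy (or superheavy) set, and $\pi_1(\Gamma_0)\to\pi_1(U)$ is onto. Then a homeomorphism supported in $U$ carries $\Gamma_0$ to a heavy (or superheavy) set of volume zero.*

For example, every neighborhood of a heavy Lagrangian sphere contains a heavy arc.

**Two balls.** The second result involves no limiting process.

**Theorem B (summary).** *Let $B\subset M$ be an open Darboux ball, however small, and let $\epsilon>0$. There are Hamiltonian diffeomorphisms $\phi_1,\phi_2$ such that $\phi_1(B)\cup\phi_2(B)$ is $\epsilon$-full. In particular, three open sets with stably displaceable closures cover $M$.*

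**Floer theory.** Theorems A(1) and B use no holomorphic curves. The next result translates them into Floer theory, with the foundations specified in §2.2.

**Theorem C (summary).** *Let $K$ be compact and $\epsilon$-full.*

1. *Recovery. The cohomology of the cone of $SC^*_M(M)\to SC^*_M(K)$ is annihilated by $T^\epsilon$. In particular, (1.1) is an isomorphism.*
2. *Rigidity. $K$ is superheavy for every nonzero idempotent.*
3. *Barrier property. $K$ meets every symplectically embedded ball of capacity greater than $\epsilon$.*

The graphs of Theorem A(1) therefore meet all their images under symplectomorphisms. They also meet every Lagrangian with nonzero Floer cohomology, since such Lagrangians are heavy [FOOO].

For small closed balls $B_1,B_2$ as in Theorem B, the groups $SH^*_M(\,\cdot\,;\Lambda)$ of $B_1$, $B_2$ and $B_1\cap B_2$ vanish by displaceability. The group of $B_1\cup B_2$ is $QH^*(M;\Lambda)$. So on every $M$, descent without Poisson commutativity fails as badly as possible, even for two pieces of arbitrarily small boundary depth.

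**Remark 1.1.** Proposition 8.2 shows that the results are optimal: no zero-dimensional set is heavy, and two stably displaceable sets never cover $M$. We do not determine the Hausdorff dimension of our graphs, or whether the hypothesis on $\pi_1$ is necessary. The deformation and generation conjectures of [Gr] concern Liouville domains and are not addressed here.

### 1.3. Rigid sets and dimension

Biran [Bi] discovered that Lagrangian skeleta can be barriers. Entov and Polterovich [EP06, EP09] introduced stems and heavy sets, with examples including codimension-one skeleta and products of $n$ graphs. Heaviness and fullness of Lagrangian skeleta are studied in [TV, BSV, JK]. Mak, Sun and Varolgunes [MSV] prove that $K$ is heavy exactly when $SH^*_M(K;\Lambda)\neq0$. Barriers of codimension two appear in [HHO].

Rigid sets of Hausdorff dimension $n$ are studied in [SZ]. In the other direction, countably $n$-rectifiable subsets of $\mathbb R^{2n}$ with zero $n$-dimensional measure are instantly displaceable [GZ]. Theorem A shows that no purely topological hypothesis of this kind suffices in positive dimension.

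The closest precursor of our method is McLean's theorem that partly stratified symplectic subsets are stably displaceable [Mc, Proposition 6.20]; see also [LS, Gü]. Section 3 gives a relative, quantitative form of this phenomenon. It uses suspensions of Hamiltonian loops, in the spirit of [Po, EP09]. We also borrow three classical devices: stretching toward a dual skeleton [St], changing one coordinate at a time [Kl], and transporting small cubes [Ka, RS].

### 1.4. Proof overview

Call an open set large if its complement can be lifted off $M\times S^1$ in $M\times T^*S^1$ with little energy. We first show that a large set stays large when a compact piece of a codimension-two symplectic submanifold is deleted. This lets us delete the codimension-two skeleton of a fine triangulation. What remains consists of small cells communicating through their walls.

Further deletions cut the walls into tiles. We lift the tiles to different heights and slide them into stacks. After this Hamiltonian isotopy, the cells communicate only through finitely many arbitrarily small *necks*. Theorem B follows by putting the necks in one ball and the cells in another.

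For Theorem A we choose a curve which sweeps back and forth through the large set, and assign to each cell a nearby parameter on the curve. Adjacent cells may receive distant parameters. The curve is designed so that these parameters can be brought together while their images stay close. We drag each neck along the resulting path. Since $d\ge4$, the paths can be kept clear of each other and of the large set. The large set now maps continuously to the curve with small fibers. Iterating this construction produces the homeomorphism $f$.

### 1.5. Organization of the paper

Section 2 fixes conventions. Sections 3, 4 and 5 construct the deletions, the necks and the finger moves. Sections 6, 7 and 8 prove Theorems A, B and C.

## 2. Basics

### 2.1. Notation and conventions

Fix a Riemannian metric on $M$. A map is *$\delta$-small* if it moves every point by less than $\delta$. We write $A\Subset B$ if $\overline A$ is a compact subset of $B$. A *symplectic hypersurface* is a symplectic submanifold of real codimension two, not necessarily closed. We put $I=[0,1]$.

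Hamiltonian vector fields are defined by $\omega(X_H,\cdot)=dH$, and $\omega=\sum dq_i\wedge dp_i$ in Darboux coordinates. On $T^*S^1=\mathbb R\times\mathbb R/\mathbb Z$ we use coordinates $(r,\theta)$ and the form $dr\wedge d\theta$.

We often use two elementary moves.

- A compact set in a Darboux chart can be translated by a Hamiltonian diffeomorphism supported in any neighborhood of the region it sweeps out.
- One end of a smooth embedded arc can be carried to the other by a Hamiltonian diffeomorphism supported in any neighborhood of the arc.

### 2.2. The Hamiltonian Floer package

This subsection is used only for Theorem A(2), through Proposition 3.4(2), and in Section 8. We work over $\mathbb Q$. Outside the range of classical transversality, we assume as usual a theory of virtual counts with the standard properties listed below.

For a nonzero idempotent $e$ of quantum cohomology, let $c(e,F)$ be the spectral invariant of $F\in C^\infty(M)$, with the signs of [EP09]. Put
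$$c(F)=c(1,F),\qquad \zeta_e(F)=\lim_{t\to\infty}c(e,tF)/t .$$
A compact set $K$ is *$e$-heavy* if $\zeta_e(F)\geq\min_KF$ for all $F$. It is *$e$-superheavy* if $\zeta_e(F)\le\max_KF$ for all $F$. Both notions are Hamiltonian invariant. A superheavy set is heavy and meets every heavy set.

**(F1)** [Oh] The function $c(e,\cdot)$ is monotone, $c(e,F+t)=c(e,F)+t$, and $c(0)=0$. If $\{F,G\}=0$, then $c(e,F+G)\le c(e,F)+c(G)$. In particular, $\zeta_e\le\zeta_1\le c$.

**(F2)** [Us] If $F\ge0$, then $c(F)$ is at most the displacement energy of its support. If $F$ is Hofer–Zehnder admissible, then $c(F)=\max F$.

**(F3)** [EP09] Let $S^2$ be a round sphere of any area. Its equator $S^1$ is superheavy. On $M\times S^2$ we have
$$c(e\otimes1,F\oplus G)=c(e,F)+c(G).$$
If $K$ is $e$-heavy or $e$-superheavy, then $K\times S^1$ has the same property for $e\otimes1$.

For nondegenerate $H$, let $HF(H)$ be Floer cohomology over $\Lambda_{\ge0}$, weighted by topological energy as in [Va, Gr]. For autonomous $F$, put $HF(F)=\varinjlim_{H<F}HF(H)$.

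**(F4)** [Va, AGV, MSV] We have $HF(0)=H^*(M)\otimes\Lambda_{>0}$, and continuation maps become isomorphisms over $\Lambda$. For commuting $F,G$ there is a product $HF(F)\otimes HF(G)\to HF(F+G)$ compatible with continuation. The class $T^t\cdot1\in HF(0)$ acts as multiplication by $T^t$. If $F\geq0$ and $t>c(F)$, this class lies in the image of $HF(-F)$.

Finally, $SC^*_M(K)$ is the $T$-adic completion of the Floer telescope of a cofinal sequence of Hamiltonians which are negative on $K$.

## 3. Deleting sets of codimension two

### 3.1. Shears

A *shear* is the time-one map $\Phi$ of a Hamiltonian $F_s(x,\theta)$ on $M\times T^*S^1$ which is independent of $r$. Let $\phi^s_\theta$ be the flow of $F_s(\cdot,\theta)$ on $M$, and put $\phi_\theta=\phi^1_\theta$. Then
$$\Phi(x,r,\theta)=\bigl(\phi_\theta(x),\,r+a_\Phi(x,\theta),\,\theta\bigr),\qquad a_\Phi(x,\theta)=\int_0^1(\partial_\theta F_s)(\phi^s_\theta(x),\theta)\,ds .$$
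We call $a_\Phi$ the *height*. An inequality for the height on a subset of $M$ is understood to hold for all $\theta$.

Let $\|\Phi\|$ be the infimum of $2\int_0^1\max|F_s|\,ds$ over such generators. We say that $\Phi$ is supported in $V\subset M$ if it has a generator with compact support in $V\times S^1$. Shears form a group, and
$$a_{\Psi\Phi}(x,\theta)=a_\Phi(x,\theta)+a_\Psi(\phi_\theta(x),\theta),\qquad\|\Psi\Phi\|\le\|\Psi\|+\|\Phi\|. \tag{3.1}$$

The *$k$-fold acceleration* of $\Phi$ is generated by $F_s(x,k\theta)$. Its height is $k\,a_\Phi(x,k\theta)$. Acceleration does not increase the norm or the support, and it leaves the set of maps $\phi_\theta$ unchanged.

Our basic example is on $\mathbb C$, with $w=q+ip$:
$$F^0(w,\theta)=\chi(w)\,(q\cos2\pi\theta-p\sin2\pi\theta). \tag{3.2}$$
Here $\chi=1$ near the closed unit disc, and $\chi$ is supported in $|w|<2$. The orbit of the origin is $(q,p)=-s(\sin2\pi\theta,\cos2\pi\theta)$. Along it $\partial_\theta F^0=2\pi s$, so the height at the origin is $\pi$.

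**Lemma 3.1.** *Let $Z$ be a compact subset of $\{w=0\}$ in a Darboux chart $(w,z)\in\mathbb C\times\mathbb C^{n-1}$. Let $V\supset Z$ be open, and let $\eta,A>0$. There is a shear $\Phi$ supported in $V$ such that $\|\Phi\|<\eta$, every $\phi_\theta$ is $\eta$-small, and*
$$a_\Phi>-\eta\ \text{ on }M,\qquad a_\Phi>A\ \text{ on }Z .$$

*Proof.* Put $C=\max|\partial_\theta F^0|$. Choose $b>0$ with $Cb<\eta$, and an integer $N$ with $Nb>A$.

Let $V'$ be any neighborhood of $Z$. Choose a cutoff $0\le\kappa(z)\le1$ which equals $1$ near $Z$ and satisfies $\{0\}\times\operatorname{supp}\kappa\subset V'$. For small $\delta$, the Hamiltonian
$$\delta^2\kappa(z)F^0(w/\delta,\theta)$$
is supported in $V'$. Its height is $\pi\delta^2$ on $Z$, and has absolute value at most $C\delta^2$ everywhere. Its norm is $O(\delta^2)$, and it moves points of $M$ by $O(\delta)$.

Take $\delta^2=b/k$ with $k$ large, and accelerate $k$ times. The resulting shear is supported in $V'$, and its norm and displacement in $M$ are less than $\eta/N$. Its height is $\pi b$ on $Z$ and at least $-Cb$ everywhere. These two values do not depend on $V'$.

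Set $V_1=V$. Given $V_j$, let $\Phi_j$ be such a shear supported in $V_j$. Let $V_{j+1}\subset V_j$ be a neighborhood of $Z$ on which $a_{\Phi_j}>b$. Put $\Phi=\Phi_1\cdots\Phi_N$.

By (3.1), $a_\Phi(x,\theta)$ is a sum of $N$ terms. The $j$-th is the height of $\Phi_j$ at the image of $x$ under $\Phi_{j+1}\cdots\Phi_N$, a shear supported in $V_{j+1}$. This term exceeds $b$ if $x\in V_{j+1}$, and it vanishes if $x\notin V_j$. At most one index falls under neither case, and its term is at least $-Cb$. Hence $a_\Phi>-\eta$ everywhere and $a_\Phi>Nb$ on $Z$. ∎

**Lemma 3.2.** *There is $\lambda=\lambda(n)>0$ with the following property. For every open $U\subset M$ and all $\eta,A>0$, there are a compact $Z\subset U$ with $\operatorname{vol}Z\geq\lambda\operatorname{vol}U$ and a shear $\Phi$ supported in $U$, such that $\|\Phi\|<\eta$ and $a_\Phi>A$ on $Z$.*

*Proof.* Use (3.2) on $\mathbb C^n$, with a cutoff in all variables, and rescale. A Darboux ball of radius $2\delta$ then supports a Hamiltonian of size $O(\delta^2)$ whose height is positive on a concentric closed ball. The inner ball occupies a fixed fraction of the volume.

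Choose finitely many disjoint small Darboux balls filling half the volume of $U$. Add their Hamiltonians and accelerate. Let $Z$ be the union of the inner balls. ∎

### 3.2. Flexible families

**Definition 3.3.** A family $\mathcal U$ of nonempty open subsets of $M$ is *flexible* if the following hold.

- **(U1)** An open set containing a member is a member. Every member $U$ contains a member $U'\Subset U$.
- **(U2)** $\mathcal U$ is invariant under Hamiltonian diffeomorphisms.
- **(U3)** If $U\in\mathcal U$ and $Z$ is a compact subset of a symplectic hypersurface, then $U\setminus Z\in\mathcal U$.
- **(U4)** Every member contains members of arbitrarily small volume.

Let $\mathcal U_\epsilon$ consist of the open sets $U$ for which some shear of norm less than $\epsilon$ has positive height on $M\setminus U$. Clearly $M\in\mathcal U_\epsilon$. Members are nonempty, because heights have mean zero on $M\times S^1$.

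Every member $U$ of $\mathcal U_\epsilon$ is $\epsilon$-full. Indeed, the shear moves $(M\setminus U)\times S^1$ into $\{r>0\}$, and its generator may be cut off at large $|r|$.

**Proposition 3.4.**

1. *The family $\mathcal U_\epsilon$ is flexible.*
2. *The open sets containing a compact $e$-heavy set form a flexible family. The same holds for $e$-superheavy sets.*

*Proof.* In all cases (U1) and (U2) are immediate. For (U3) it suffices to treat $Z$ as in Lemma 3.1, since a general $Z$ is a finite union of such sets. For (U4) it suffices, by iteration, to delete the set $Z$ of Lemma 3.2.

(1) Let $\Psi$ witness $U\in\mathcal U_\epsilon$, and put $X=M\setminus U$. Choose $\eta$ so that $\|\Psi\|+\eta<\epsilon$ and $a_\Psi>\eta$ on the $\eta$-neighborhood of $X$. Choose $A>\max|a_\Psi|$. Let $\Phi$ be given by Lemma 3.1 or Lemma 3.2. By (3.1), $\Psi\Phi$ has norm less than $\epsilon$ and positive height on $X\cup Z$.

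(2) For a compact set $K$ and a shear $\Phi$, define the compact set
$$K^\Phi=\{x:\ a_\Phi(x,\theta)=0\text{ and }\phi_\theta(x)\in K\text{ for some }\theta\}.$$
It is the projection to $M$ of $L\cap\{r=0\}$, where $L=\Phi^{-1}(K\times S^1)$.

Regard a long segment of $T^*S^1$ as an equatorial band in a large sphere with moment map $r$, and cut off $\Phi$ at large $|r|$. If $K$ is heavy, then so is $L$, by (F3). Also by (F3),
$$\zeta_e(F)=\zeta_{e\otimes1}(F+tr^2)\geq\min_L\,(F+tr^2)$$
for all $t$. Letting $t\to+\infty$ shows that $K^\Phi$ is nonempty and heavy. If $K$ is superheavy, use maxima and let $t\to-\infty$.

Now suppose $K\subset U$. Take $\Phi$ from Lemma 3.1 with $\eta$ small, or from Lemma 3.2. In both cases $K^\Phi\subset U\setminus Z$. ∎

From here until the end of Section 6, $\mathcal U$ is an arbitrary flexible family.

### 3.3. Deleting a skeleton

**Lemma 3.5.** *Let $U\in\mathcal U$ and let $Z$ be compact. Then $U\setminus Z\in\mathcal U$ in each of the following cases.*

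1. *$Z$ lies in finitely many smooth embedded arcs.*
2. *$Z\subset\{f=g=0\}$ for smooth functions defined near $Z$, and for some $k$ the functions $g,X_fg,\dots,X_f^kg$ have no common zero on $Z$.*

*Proof.* (1) Locally an arc is the $q_1$-axis of a Darboux chart, so it lies in $\{q_2=p_2=0\}$. Apply (U3) finitely many times.

(2) Put $g_j=X_f^jg$ and $Z_j=Z\cap\{g_0=\dots=g_j=0\}$. Then $Z_k=\emptyset$ and $Z_0=Z$. Suppose $U\setminus Z_{j+1}\in\mathcal U$, and choose a member $U'\Subset U\setminus Z_{j+1}$. The compact set $Z_j\cap\overline{U'}$ lies in
$$\{f=g_j=0,\ g_{j+1}\neq0\}.$$
This is a symplectic hypersurface, because $\{f,g_j\}=\pm g_{j+1}$. Thus $U'\setminus Z_j$ is a member, and so is $U\setminus Z_j$. Conclude by downward induction. ∎

**Lemma 3.6.** *For $U\in\mathcal U$ there are arbitrarily fine smooth triangulations $\mathcal T$ of $M$ with $U\setminus\mathcal T^{(d-2)}\in\mathcal U$.*

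*Proof.* Start with any fine smooth triangulation, and treat its closed $(d-2)$-simplices in turn. Suppose the closure of a member $U'\subset U$ misses those already treated. The next simplex $S$ lies in $\{f=g=0\}$, where $df$ and $dg$ are independent near $S$.

Since $X_f\ne0$, the equations $X_f^jg=0$ for $0\le j\le d$ define a submanifold of codimension $d+1$ in the space of $d$-jets. By Thom transversality, $g$ has an arbitrarily $C^\infty$-small perturbation $\tilde g$ which satisfies these equations at no point.

Near $S$, the set $\{f=\tilde g=0\}$ is a small normal graph over $\{f=g=0\}$. So an arbitrarily small diffeomorphism of $M$ carries $S$ into it. Apply this diffeomorphism to the triangulation. The earlier simplices still miss $\overline{U'}$, and Lemma 3.5(2) deletes the image of $S$. ∎

**Lemma 3.7.** *Let $U\in\mathcal U$ and $\eta>0$. There is a graph $Y\subset U$ with the following property. For every open $W\supset Y$ there is an $\eta$-small bi-Lipschitz homeomorphism $h$, compactly supported in $U$ and isotopic to the identity, such that $h^{-1}(W)\in\mathcal U$.*

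*Proof.* Choose a member $U_1\Subset U$. Apply Lemma 3.6 to $U_1$, with mesh much smaller than $\eta$ and than the distance from $U_1$ to $M\setminus U$. Choose a member $U_2\Subset U_1\setminus\mathcal T^{(d-2)}$.

For each closed $d$-simplex meeting $\overline{U_2}$, join its barycenter to the barycenters of its facets. Let $Y$ be the union of these segments. For a vertex $v$ of the barycentric subdivision, put $\mu_v=\mu$ if $v\in Y$, and $\mu_v=1$ otherwise. In barycentric coordinates define
$$h_\mu\Bigl(\sum x_vv\Bigr)=\frac{\sum\mu_vx_vv}{\sum\mu_vx_v}.$$
This map restricts to a diffeomorphism of every closed simplex of the subdivision. It is $\eta$-small and supported in $U$, and $h_1$ is the identity.

On $\overline{U_2}$ the sum $\sum_{v\in Y}x_v$ has a positive lower bound. Hence $h_\mu(\overline{U_2})\subset W$ for large $\mu$. ∎

## 4. Necks

**Lemma 4.1 (Stacking).** *Let $U\in\mathcal U$ and $\eta>0$. Let $A$ be a compact subset of a regular level $\{f=0\}$ of a function defined near $A$. There is a finite set $P\subset A$ with the following property. For every open $O\supset P$ there are a member $U'\Subset U$ and an $\eta$-small Hamiltonian diffeomorphism $\phi$ such that*
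$$\phi(\overline{U'}\cap A)\subset O .$$

*Proof.* Each $x\in A$ is the center of a Darboux ball $B_x$ of diameter less than $\eta/2$ in which $p_1=f$. Choose a finite set $P\subset A$ such that the corresponding balls of half the radius cover $A$.

Given $O$, cover $A$ by finitely many open round $(d-1)$-balls $D_j\subset\{f=0\}$ of a small radius $\delta$. Here $D_j$ is taken in a chart $B_{x(j)}$ with $x(j)\in P$, and its center $y_j$ lies in the ball of half the radius.

The sphere $\partial D_j$ is given by $f=g=0$, where $g=|y-y_j|^2-\delta^2$. Since $X_f=\partial_{q_1}$, we have $X_f^2g=2$. By Lemma 3.5 there is a member $U'\Subset U\setminus\bigcup\partial D_j$. The *tiles*
$$A_j=(\overline{U'}\cap A\cap D_j)\setminus\bigcup_{i<j}D_i$$
are disjoint compact sets with union $\overline{U'}\cap A$.

First translate each $A_j$ in the $p_1$-direction of its chart by an amount $t_j$. Take the $t_j$ distinct, and so small that these translations can be performed with disjoint supports.

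Next translate the $j$-th lifted tile by $-y_j$. It sweeps out a compact subset of $B_{x(j)}\cap\{f=t_j\}$. These sets lie in different levels of $f$, so the second translations can also be performed with disjoint supports.

Each of the two stages is $\eta/2$-small. The tile $A_j$ ends within $\delta+|t_j|$ of $x(j)$ in its chart. For small $\delta$ and $t_j$ it therefore ends in $O$. ∎

**Corollary 4.2.** *Let $U\in\mathcal U$ and $\delta>0$. There is a finite set $P\subset U$ with the following property. For every open $O\supset P$ there is a member $U'\Subset U$ such that $\overline{U'}\setminus O$ is a finite disjoint union of compact sets of diameter less than $\delta$.*

*Proof.* By Lemma 3.6, choose $\mathcal T$ of mesh less than $\delta/2$ and a member $U_1\Subset U\setminus\mathcal T^{(d-2)}$. The set $A=\overline{U_1}\cap\mathcal T^{(d-1)}$ is a disjoint union of compact subsets of open facets. So Lemma 4.1 applies to $U_1$ and $A$. Take $\eta$ smaller than $\delta/4$ and than the distance from $U_1$ to $M\setminus U$.

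We obtain $P$ and, for each $O$, a member $U_2\Subset U_1$ and a map $\phi$. Put $U'=\phi(U_2)$. The compact set $\overline{U'}\setminus O$ is covered by the images under $\phi$ of the open $d$-simplices. These are disjoint open sets of diameter less than $\delta$. ∎

## 5. Finger moves

### 5.1. Snakes

Let $G$ be a finite graph without isolated vertices, and let $\beta:G\to Q$ be a continuous map to a metric space. A finite set $S\subset G$ is *$\epsilon$-foldable* if there are paths $\alpha_t:I\to G$, for $t\in S$, with $\alpha_t(0)=t$ and a common endpoint, such that
$$\operatorname{diam}\{\beta(\alpha_t(u)):t\in S\}<\epsilon\qquad\text{for all }u\in I .$$

We call $\beta$ an *$\epsilon$-snake* if there are $\delta>0$ and a map $s:Q\to G$ with finite image such that:

- $\operatorname{dist}(\beta(s(q)),q)<\epsilon$ for all $q\in Q$;
- $s(A)$ is $\epsilon$-foldable whenever $\operatorname{diam}A<\delta$.

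The map $s$ need not be continuous. The model is a path sweeping a square row by row, in alternating directions. Two nearby points in adjacent rows can walk side by side to the turn between those rows.

Products carry the maximum metric.

**Lemma 5.1.** *Let $G$ be a graph with a metric inducing its topology. For all $k\geq0$ and $\epsilon>0$ there is a continuous $\xi:G\to I^k$ such that $(\mathrm{id},\xi):G\to G\times I^k$ is an $\epsilon$-snake.*

*Proof.* We argue by induction on $k$, for all graphs at once. There is an $\epsilon$-snake $\beta:I\to I^k$, with data $s'$ and $\delta'$. For $k=0$ it is the constant map. For $k\geq1$ it comes from the case $k-1$ applied to the graph $I$.

Subdivide $G$ so that closed stars of vertices have diameter less than $\epsilon$. Let $z:G\to I$ vanish at the vertices, equal $1$ at the midpoints of edges, and map each half-edge homeomorphically onto $I$. Put $\xi=\beta\circ z$.

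For $(t,v)\in G\times I^k$, choose a half-edge containing $t$. Let $s(t,v)$ be the point of this half-edge at which $z=s'(v)$. Then $s$ has finite image and satisfies the first condition.

Choose $\delta\le\delta'$ so that every subset of $G$ of diameter less than $\delta$ lies in the open star of a vertex. Let $A\subset G\times I^k$ have diameter less than $\delta$. The points of $s(A)$ then lie on edges incident to a single vertex $w$, and their $z$-values form an $\epsilon$-foldable set for $\beta$. Move them in three stages.

1. Move each point within its half-edge, so that the $z$-values follow the folding paths for $\beta$ and become equal.
2. Raise the common value of $z$ to $1$. All points are now midpoints of edges at $w$.
3. Lower the common value of $z$ to $0$ along the half-edges ending at $w$.

All points arrive at $w$ without leaving its closed star. Their $\xi$-values stay within $\epsilon$ of each other in the first stage, and agree afterwards. ∎

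### 5.2. Mapping a member to a graph

Let $\Gamma_0$ be a graph in $M$. Since $M$ is orientable, a regular neighborhood of $\Gamma_0$ is an orientable one-handlebody. It therefore embeds smoothly in $\mathbb R^d$. Let $G\subset\mathbb R^d$ be the image of $\Gamma_0$, and let $\iota$ be the inverse embedding.

Use the maximum norm on $\mathbb R^d$, and write $N_\rho$ for the open $\rho$-neighborhood of $G$. Choose $R>0$ and $C_0\geq1$ so that $\iota$ is defined near $\overline{N_{4R}}$ and there is a retraction $\pi:\overline{N_{4R}}\to G$ with
$$|\pi(y)-y|\le C_0\operatorname{dist}(y,G).$$
The usual retraction in barycentric coordinates is Lipschitz near the graph, so it has this property.

A *stage* is a pair $(H,\rho)$, where $H:N_{4R}\to M$ is a bi-Lipschitz embedding, $4C_0\rho\le R$, and $H(N_\rho)\in\mathcal U$. When working with a stage, we identify $N_{4R}$ with its image. Distances then refer to $\mathbb R^d$. Smooth arcs and Hamiltonian diffeomorphisms still refer to the structure of $M$.

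**Proposition 5.2.** *Let $(H,\rho)$ be a stage and let $0<\epsilon<R/10$. There are a member $U'\Subset N_R$ and continuous maps $\sigma:G\to N_R$ and $\ell:\overline{U'}\to G$ such that*
$$|\sigma(t)-t|\le C_0\rho\quad(t\in G),\qquad|\sigma(\ell(y))-y|<5\epsilon\quad(y\in\overline{U'}).$$

*Proof.* Lemma 5.1 gives an $\epsilon$-snake $(\mathrm{id},\xi):G\to G\times[-C_0\rho,C_0\rho]^d$, with associated map $s$. Put
$$\sigma(t)=t+\xi(t),\qquad s_1(y)=s\bigl(\pi(y),y-\pi(y)\bigr)\quad(y\in N_\rho).$$
Then $|\sigma(s_1(y))-y|<2\epsilon$. By uniform continuity of $\pi$, there is $0<\delta<\epsilon$ such that $s_1(A)$ is $2\epsilon$-foldable for $\sigma$ whenever $\operatorname{diam}A\le8\delta$.

*Step 1: the paths.* Choose a member $U_1\Subset N_\rho$. Cover $\overline{U_1}$ by open cubes $Q_x\subset N_\rho$ of diameter less than $\delta$, whose centers $x$ form a finite set $P_0$. For $x\in P_0$ put
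$$S_x=s_1\bigl(\{y\in N_\rho:|y-x|<4\delta\}\bigr).$$
Choose folding paths $\alpha_{x,t}$ for $t\in S_x$, and call their common endpoint $t_x$.

The path $\sigma\circ\alpha_{x,s_1(x)}$ starts at distance less than $2\epsilon$ from $x$. Translate it to start at $x$, and perturb. By general position we obtain pairwise disjoint smooth embedded arcs $\gamma_x$ with $\gamma_x(0)=x$ and
$$|\gamma_x(u)-\sigma(\alpha_{x,t}(u))|<4\epsilon\qquad(t\in S_x,\ u\in I). \tag{5.1}$$

Choose disjoint thin compact neighborhoods $T_x$ of these arcs. Choose continuous functions $u_x:T_x\to I$, equal to $0$ near $\gamma_x(0)$ and to $1$ near $\gamma_x(1)$, with
$$|y-\gamma_x(u_x(y))|<\delta\qquad(y\in T_x). \tag{5.2}$$

*Step 2: clearing the paths.* Let $Z=\bigcup_x(\gamma_x\cap\operatorname{supp}u_x)$. This compact set misses $P_0$. By Lemma 3.5(1) there is a member $U_2\Subset U_1\setminus Z$.

Each $Q_x\setminus Z$ is connected. So every point of $\overline{U_2}$ lies in a connected open set $W\Subset Q_x\setminus Z$ containing $x$, for some $x\in P_0$. Cover $\overline{U_2}$ by finitely many such sets $W$, and let $U_3$ be their union. Then $U_3$ is a member and $\overline{U_3}\cap Z=\emptyset$.

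The compact set $\overline{U_3}\cap\operatorname{supp}u_x$ thus misses $\gamma_x$. After shrinking $T_x$, we have
$$u_x=0\quad\text{on }T_x\cap\overline{U_3}. \tag{5.3}$$

Choose a Hamiltonian diffeomorphism $\psi$, generated in the interiors of the $T_x$, with $\psi(x)=\gamma_x(1)$ for all $x\in P_0$. Choose open neighborhoods $E_x\Subset\operatorname{int}T_x$ of the points $x$ such that $u_x\circ\psi=1$ on $\overline{E_x}$. Put $E=\bigcup E_x$.

*Step 3: placing the necks.* Apply Corollary 4.2 to $U_3$, with pieces of diameter less than $\delta$. It gives a finite set $P\subset U_3$. Join the points of $P$ to $E$ by disjoint smooth arcs, each inside one of the sets $W$. Moving along them gives a $\delta$-small Hamiltonian diffeomorphism $\phi$, supported in $U_3$, with $\phi(P)\subset E$.

Use $O=\phi^{-1}(E)$ in the corollary, and then apply $\phi$. We obtain a member $U_4\Subset U_3$ whose closure $K$ satisfies
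$$K\setminus E=K_1\sqcup\dots\sqcup K_m,\qquad K_i\text{ compact},\quad\operatorname{diam}K_i<3\delta .$$

Pick $y_i\in K_i$ and put $\tau_i=s_1(y_i)$. If $y\in K_i\cap T_x$, then (5.2) and (5.3) give $|y-x|<\delta$. In that case $|y_i-x|<4\delta$, so $\tau_i\in S_x$.

*Step 4: dragging the necks.* Put $U'=\psi(U_4)$. For $y\in K$ define
$$\ell(\psi(y))=\begin{cases}\tau_i,&y\in K_i\setminus\bigcup_x\operatorname{int}T_x,\\ \alpha_{x,\tau_i}\bigl(u_x(\psi(y))\bigr),&y\in K_i\cap T_x,\\ t_x,&y\in K\cap\overline{E_x}.\end{cases}$$

These formulas are continuous on finitely many closed sets covering $K$. The first two overlap on $K_i\cap\partial T_x$. There $\psi(y)=y$ and $u_x(y)=0$, so both give $\tau_i$. The last two overlap where $u_x(\psi(y))=1$, so both give $t_x$. There are no other overlaps. Hence $\ell$ is continuous.

In the first case $\psi(y)=y$, and $|\sigma(\tau_i)-y|<2\epsilon+3\delta$. In the other two cases $\psi(y)\in T_x$, and (5.1) and (5.2) give
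$$|\sigma(\ell(\psi(y)))-\psi(y)|<4\epsilon+\delta .$$
Both bounds are below $5\epsilon$. Finally, $C_0\rho+5\epsilon<R$, so $U'\Subset N_R$. ∎

## 6. Construction of the graph

### 6.1. Moving graphs by small diffeomorphisms

In the next lemma, smoothness refers to $\mathbb R^d$.

**Lemma 6.1.** *Let $Y\subset N_R$ be a finite union of Lipschitz arcs. Let $g:Y\to\mathbb R^d$ be continuous, with $|g(y)-y|<\epsilon\le R/2$. Then $g$ is a uniform limit of restrictions $h|_Y$, where $h$ is a $2\epsilon$-small diffeomorphism which is compactly supported in $N_{4R}$, isotopic to the identity there, and has Jacobian at least $4^{-d}$.*

*Proof.* Choose a smooth cutoff $0\le\chi\le1$ with compact support in $N_{4R}$, equal to $1$ on $N_{2R}$, such that $|\partial_i\chi|\le1/R$. Let $\pi_i$ be the projection forgetting the $i$-th coordinate. We correct the coordinates in turn.

Suppose the first $i-1$ coordinates have been corrected. Let $h'$ be the map constructed so far, and put $Y'=h'(Y)$. The secant directions of $Y'$ form a set of Hausdorff dimension at most two in $\mathbb{RP}^{d-1}$. Since $d\geq4$, this set is null. So an arbitrarily small rotation makes $\pi_i$ injective on $Y'$. Cut this rotation off to a $C^1$-small diffeomorphism, and absorb it into $h'$.

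The required correction $g_i(y)-h'(y)_i$ is now a continuous function of $\pi_i(h'(y))$. Its absolute value is less than $\epsilon$, provided the rotations so far were small enough. Approximate it by a smooth function $v$ on $\mathbb R^{d-1}$ with $|v|<\epsilon$, and compose with
$$y\longmapsto y+\chi(y)\,v(\pi_iy)\,e_i .$$
This map has Jacobian $1+v\,\partial_i\chi\geq1/2$. It is increasing on each line parallel to $e_i$, so it is a diffeomorphism. Scaling $v$ gives an isotopy to the identity.

Apart from the arbitrarily small rotations, each coordinate changes once, by less than $\epsilon$. In particular the graph stays in $N_{2R}$, and the composite has the stated properties. ∎

### 6.2. The inductive step

Put $C_1=5C_0$.

**Proposition 6.2.** *Let $(H,\rho)$ be a stage and let $\eta>0$. There are $\rho'\le\rho/3$ and a $C_1\rho$-small bi-Lipschitz homeomorphism $g$ of $N_{4R}$, compactly supported and isotopic to the identity, such that $H'=H\circ g$ has the following properties.*

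1. *$(H',\rho')$ is a stage.*
2. *$\operatorname{dist}_M(H'(x),H'(y))<\eta$ whenever $|x-y|\le C_1\rho'$.*
3. *$\operatorname{vol}H'(N_{2C_1\rho'})<\eta$.*

*Proof.* Let $\epsilon$ be small, and take $\sigma$, $U'$ and $\ell$ from Proposition 5.2. By (U4) we may shrink $U'$ to have Lebesgue measure less than $\epsilon$.

Apply Lemma 6.1 to $\sigma$. It gives a $4C_0\rho$-small diffeomorphism $m$ whose restriction to $G$ is so close to $\sigma$ that
$$|m(\ell(y))-y|<5\epsilon\qquad(y\in\overline{U'}).$$
Choose $\rho'\le\rho/3$ so small that $m(N_{2C_1\rho'})$ has measure less than $\epsilon$, and $|m(x)-m(y)|<\epsilon$ whenever $|x-y|\le C_1\rho'$.

Let $Y\subset U'$ be the graph of Lemma 3.7, chosen so that its homeomorphisms are $\epsilon$-small. Since $H$ is bi-Lipschitz, $Y$ is a finite union of Lipschitz arcs in $\mathbb R^d$. Apply Lemma 6.1 to $m\circ\ell|_Y$. We obtain a $10\epsilon$-small diffeomorphism $h_2$ with $h_2(Y)\subset m(N_{\rho'})$.

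The set $W=h_2^{-1}m(N_{\rho'})$ is a neighborhood of $Y$. Lemma 3.7 gives an $\epsilon$-small $h_1$, supported in $U'$, with $h_1^{-1}(W)\in\mathcal U$. Put
$$g=h_1^{-1}\circ h_2^{-1}\circ m .$$

Then $g(N_{\rho'})\in\mathcal U$, which is (1). We have $|g-m|<11\epsilon$, so $g$ is $C_1\rho$-small when $\epsilon$ is small. If $|x-y|\le C_1\rho'$, then $|g(x)-g(y)|<23\epsilon$. Finally,
$$g(N_{2C_1\rho'})\subset U'\cup h_2^{-1}m(N_{2C_1\rho'}),$$
and this set has measure less than $(1+4^d)\epsilon$. Since $H$ is Lipschitz, (2) and (3) hold for small $\epsilon$. ∎

### 6.3. Passage to the limit: Theorem A

**Theorem A.** *Let $\mathcal U$ be flexible and let $U\in\mathcal U$ be connected. Let $\Gamma_0\subset U$ be a connected graph such that $\pi_1(\Gamma_0)\to\pi_1(U)$ is onto. There is a homeomorphism $f$ of $M$, compactly supported in $U$ and isotopic to the identity, such that $\Gamma=f(\Gamma_0)$ has volume zero and every open neighborhood of $\Gamma$ belongs to $\mathcal U$. In particular:*

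1. *if $U=M$, then $\Gamma$ can be made $\epsilon$-full for any prescribed $\epsilon>0$;*
2. *if $U$ contains a compact $e$-heavy (or $e$-superheavy) set, then $\Gamma$ can be made $e$-heavy (or $e$-superheavy).*

*Proof.* Choose $\iota$ as in §5.2, with image in $U$. Put $\rho_0=R/(4C_0)$ and $V=\iota(N_{\rho_0})$. Let $Y\subset U$ be a graph given by Lemma 3.7.

There is a compactly supported diffeotopy of $U$ whose end map $h_0$ carries $Y$ into $V$. To construct it, first move small balls around the vertices of $Y$ into $V$. The rest of $Y$ consists of disjoint smooth arcs. By the hypothesis on $\pi_1$, they are homotopic relative to their ends into $V$, in the complement of the balls. Since $d\geq4$, a generic such homotopy is an isotopy, and it extends to an ambient isotopy.

Lemma 3.7 with $W=h_0^{-1}(V)$ gives a homeomorphism $h$. Put $f_0=h^{-1}h_0^{-1}$ and $H_0=f_0\iota$. Then $(H_0,\rho_0)$ is a stage.

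Apply Proposition 6.2 to $(H_k,\rho_k)$ with $\eta=2^{-k-1}$. Call the resulting homeomorphism $g_k$ and the new stage $(H_{k+1},\rho_{k+1})$. Extend $\iota g_k\iota^{-1}$ by the identity, and put
$$f_{k+1}=f_k\circ\iota g_k\iota^{-1}.$$
Then $H_k=f_k\iota$ for every $k$.

The map $g_k$ is $C_1\rho_k$-small. Property (2) of the stage $(H_k,\rho_k)$ therefore gives
$$\operatorname{dist}(f_{k+1},f_k)\le2^{-k}\qquad(k\ge1).$$
The formula $f_{k+1}^{-1}=\iota g_k^{-1}\iota^{-1}\circ f_k^{-1}$ gives
$$\operatorname{dist}(f_{k+1}^{-1},f_k^{-1})\le\operatorname{Lip}(\iota)\,C_1\rho_k .$$
Both bounds are summable. So $f_k$ and $f_k^{-1}$ converge uniformly to mutually inverse homeomorphisms $f$ and $f^{-1}$.

All the $f_k$ are supported in one compact subset of $U$ and are isotopic to the identity. The homeomorphism group of $M$ is locally contractible [EK], so $f$ is isotopic to the identity as well.

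By property (2), the member $H_k(N_{\rho_k})$ lies within $2^{-k}$ of $f_k(\Gamma_0)$. Every neighborhood of $\Gamma$ therefore contains it for large $k$. Moreover $\sum_{j\geq k}\rho_j\le\frac32\rho_k$, so
$$\Gamma\subset H_k(N_{2C_1\rho_k}).$$
Property (3) now gives $\operatorname{vol}\Gamma=0$.

For (1), take $\mathcal U=\mathcal U_\epsilon$. If $X$ is compact and disjoint from $\Gamma$, then $M\setminus X\in\mathcal U_\epsilon$, so $e_{\rm st}(X)<\epsilon$.

For (2), take the families of Proposition 3.4(2). If every neighborhood of $\Gamma$ contains a heavy set, then $\zeta_e(F)\geq\min_\Gamma F$ by continuity of $F$. The superheavy case is the same, with maxima. ∎

## 7. Two balls: Theorem B

**Theorem B.** *Let $B\subset M$ be an open Darboux ball and let $\epsilon>0$. There are Hamiltonian diffeomorphisms $\phi_1,\phi_2$ with $\phi_1(B)\cup\phi_2(B)\in\mathcal U_\epsilon$. Consequently, $M$ is covered by three open sets whose closures are stably displaceable.*

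*Proof.* We use the family $\mathcal U_\epsilon$. Call a compact set *compressible* if a Hamiltonian diffeomorphism carries it into $B$. Such a set has a compressible compact neighborhood.

A compressible set also stays compressible when finitely many points are added. Indeed, once compressed it lies in a smaller concentric closed ball. The complement of that ball is connected, and the remaining points can be moved into $B$ within it.

*Step 1: separating charts.* Apply Corollary 4.2 to $M$, with $\delta$ so small that sets of diameter less than $\delta$ lie in Darboux charts. Choose $O\supset P$ with $\overline O$ compressible. We obtain a member $U_1$ such that $\overline{U_1}\setminus O$ is covered by finitely many disjoint connected open sets $V_i$, each contained in a Darboux chart.

Choose closed balls $b_i\subset V_i$ so small that their union is compressible. By (U4) and (U1), there is a member $U_2\subset U_1$ with
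$$\operatorname{vol}\overline{U_2}<\min_i\operatorname{vol}b_i .$$
Put $K_i=(\overline{U_2}\cap V_i)\setminus O$, which is compact.

*Step 2: lattices.* In the chart of $V_i$, choose linear coordinates whose pairwise Poisson brackets are all nonzero. The codimension-two faces of a cubical lattice in these coordinates are symplectic.

Choose a compact connected subset of $V_i$ containing $K_i\cup b_i$. Let $\mathcal Q_i$ be the set of closed lattice cells which meet it. Any two of these cells are joined by a chain in $\mathcal Q_i$ whose consecutive cells share a facet. For a fine lattice, all these cells lie in $V_i$. By the volume inequality we may also assume that fewer cells meet $K_i$ than are contained in $b_i$.

By (U3), choose a member $U_3\Subset U_2$ whose closure misses all codimension-two faces of these cells. Let $A$ be the intersection of $\overline{U_3}$ with the union of their facets.

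*Step 3: the first ball.* Choose $\eta$ so that the closed $\eta$-neighborhood $O^+$ of $\overline O$ is compressible. Apply Lemma 4.1 to $U_3$, $A$ and $\eta$. Choose a neighborhood $O'$ of the resulting finite set such that $O^+\cup\overline{O'}$ is compressible.

The lemma gives a member $U_4\Subset U_3$ and an $\eta$-small Hamiltonian diffeomorphism carrying $\overline O\cup(\overline{U_4}\cap A)$ into $O^+\cup O'$. Hence
$$\overline O\cup(\overline{U_4}\cap A)\subset\phi_1(B)$$
for some Hamiltonian diffeomorphism $\phi_1$.

*Step 4: the second ball.* The compact set $L=\overline{U_4}\setminus\phi_1(B)$ lies in the interiors of the cells which meet the $K_i$. The part of $L$ in one cell can be translated into an adjacent empty cell. This can be done by a Hamiltonian diffeomorphism supported in the union of the two cells.

On a connected graph, moves to adjacent empty vertices connect any two placements of the same number of indistinguishable tokens. We can therefore move all of $L$ into $\bigcup b_i$. Thus $L$ is compressible, say $L\subset\phi_2(B)$. It follows that $U_4\subset\phi_1(B)\cup\phi_2(B)$.

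For the last assertion, choose $B$ with displaceable closure. Take the two balls together with a small neighborhood of the complement of their union. ∎

## 8. Floer theory of full sets

### 8.1. Recovering quantum cohomology: Theorem C

The following stable form of the energy–capacity inequality is a standard consequence of the product formula.

**Lemma 8.1.** *If $F\geq0$ is supported in a compact set $X$, then $c(F)\le e_{\rm st}(X)$.*

*Proof.* Suppose a compactly supported Hamiltonian of Hofer norm $E$ displaces $X\times S^1$. It then displaces $X\times\{|r|\le\eta\}$ for some $\eta>0$. Regard it as a Hamiltonian on $M\times S^2$, for a large sphere.

Choose a function $0\le\kappa(r)\le1$ supported in $|r|\le\eta$, with $\kappa(0)=1$. Put $G=(\max F)(\kappa-1)$. Then $F\oplus G\le F\kappa$. Since $G$ vanishes on the equator, $c(G)\geq\zeta_1(G)\geq0$. By (F3), (F1) and (F2),
$$c(F)\le c(F\oplus G)\le c(F\kappa)\le E .\qquad∎$$

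**Theorem C.** *Let $K\subset M$ be compact and $\epsilon$-full.*

1. *$T^\epsilon$ annihilates $H^*\operatorname{Cone}\bigl(SC^*_M(M)\to SC^*_M(K)\bigr)$. Hence restriction is an isomorphism $QH^*(M;\Lambda)\to SH^*_M(K;\Lambda)$.*
2. *$K$ is $e$-superheavy for every nonzero idempotent $e$.*
3. *The Hofer–Zehnder capacity of $M\setminus K$, and hence its Gromov width, is at most $\epsilon$.*

*Proof.* Let $\mathcal F$ be the directed set of smooth functions $F\geq0$ supported in $M\setminus K$. By Lemma 8.1, $c(F)<\epsilon$ for every $F\in\mathcal F$.

(1) Let $F\in\mathcal F$. The continuation map $\kappa:HF(0)\to HF(F)$ is injective, since its source is torsion-free and it is an isomorphism over $\Lambda$.

By (F4), some $v\in HF(-F)$ continues to $T^\epsilon\cdot1\in HF(0)$. For $x\in HF(F)$ we have $v*x\in HF(0)$, and
$$\kappa(v*x)=(T^\epsilon\cdot1)*x=T^\epsilon x .$$
Thus $T^\epsilon$ annihilates the cokernel of $\kappa$.

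Every Hamiltonian which is negative on $K$ lies below some $F\in\mathcal F$. So the restriction map between the uncompleted telescopes induces
$$HF(0)\longrightarrow\varinjlim_{F\in\mathcal F}HF(F)$$
on cohomology. Its cone $C$ is therefore a complex of free modules with $T^\epsilon H^*(C)=0$.

It remains to complete. Consider the exact sequence of towers
$$0\longrightarrow C\xrightarrow{\ T^k\ }C\longrightarrow C/T^kC\longrightarrow0 .$$
The transition maps in the left tower are multiplication by $T$. On cohomology, all sufficiently long composites of them vanish. The homotopy limit of that tower is thus acyclic, and $C\to\widehat C$ is a quasi-isomorphism. Since $\widehat C$ is the cone in the statement, (1) follows.

(2) Let $G\in C^\infty(M)$ and $t>\max_KG$. Then $G\le t+F$ for some $F\in\mathcal F$. The numbers $c(sF)$ are bounded for $s>0$, so $\zeta_1(F)=0$. By (F1), $\zeta_e(G)\le t$.

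(3) An admissible $F\in\mathcal F$ satisfies $\max F=c(F)<\epsilon$, by (F2). ∎

### 8.2. Optimality

**Proposition 8.2.**

1. *A compact set of topological dimension zero is not heavy. Neither is a sufficiently small closed ball.*
2. *$M$ is not the union of two open sets with stably displaceable closures.*

*Proof.* (1) In both cases the set is covered by finitely many disjoint open sets with displaceable closures. Choose functions $F_i\geq0$ supported in them, such that $F=\sum F_i$ equals $1$ on the set. By (F1) and (F2), $c(tF)\le\sum c(tF_i)$ is bounded for $t>0$. Hence $\zeta_e(F)\le0$, whereas heaviness would require $\zeta_e(F)\ge1$.

(2) Let $F$ and $1-F$ form a partition of unity subordinate to such a cover. These functions commute, so
$$t=c(t)\le c(tF)+c(t(1-F))\qquad(t>0).$$
The right side is bounded by Lemma 8.1, which is a contradiction. ∎
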